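\documentclass[a4paper,reqno,11pt]{article}
\usepackage[hmargin=2.3cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,color,framed,hyperref}
\definecolor{shadecolor}{rgb}{0.9,0.9,0.86}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\1{\mathbf{1}}
\def\i{\mathrm{i}}
\def\d{\mathrm{d}}
\def\pa{\partial}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\bl{{\boldsymbol\lambda}}
\def\bt{\mathbf{t}}
\def\m{\mathfrak{m}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\T{\mathcal{T}}
\def\W{\mathcal{W}}
\def\sH{\mathsf{H}}
\def\sI{\mathsf{I}}
\def\sa{\mathsf{a}}
\def\sfb{\mathsf{b}}
\def\sr{\mathsf{r}}
\def\pt{\mathsf{pt}}
\def\ve{\varepsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hilb}{Hilb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
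\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{On the spectrum of the quantum DR hierarchies and\\ the Hilbert schemes of points of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Buryak and Rossi attach to every Cohomological Field Theory (CohFT) a family of commuting operators, the quantum double ramification hierarchy.
We determine its spectrum for every semisimple CohFT of any rank, to all orders, in terms of the $R$-matrix.
For the dispersionless hierarchy of the projective plane we sum the perturbation series.
The common eigenvectors of degree $n$ correspond bijectively to the critical points of $\tr(X+Y+X^{-1}Y^{-1})$ on the $n$th multiplicative Calogero--Moser space, and all eigenvalues are given explicitly in terms of the critical point.
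A mirror theorem for the Hilbert scheme of $n$ points of $\PP^2$ follows, for every $n$: its small quantum cohomology is generically semisimple, and the eigenvalues of the first Chern class are the critical values of this trace.
\end{abstract}

\section{Introduction}

Let $c_{g,N}\colon V^{\otimes N}\to H^{\sf even}(\overline{\mathcal M}_{g,N},\C)$ be a CohFT of rank $l$, with metric $\eta$ and unit $\1$. Fix a basis $e_\alpha$ of $V$, with dual basis $e^\alpha$; repeated Greek indices are summed. Let
$\Lambda=\C[T^{\alpha,k}:1\le\alpha\le l,\ k\ge1]=\bigoplus_n\Lambda_n$, graded by $\deg T^{\alpha,k}=k$. For $k>0$ put
\[
\wh V^\alpha_k=T^{\alpha,k},\qquad \wh V^\alpha_0=V_0^\alpha,\qquad \wh V^\alpha_{-k}=k\,\eta^{\alpha\beta}\frac{\pa}{\pa T^{\beta,k}},
\]
where $V_0=V_0^\alpha e_\alpha$ is a formal parameter. With two more parameters $u,\sigma$, form the CohFT
$\wt c=\bigl(\sum_i\sigma^ic_i(\mathbb E)\bigr)\,u^{\deg}c$.
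Here $\mathbb E$ is the Hodge bundle and $\deg$ is the complex cohomological degree. For $m\ge0$ define
\be\label{K}
K_{\alpha,m}=\sum_{2g+N\ge2}\frac1{N!}\sum_{k_1+\dots+k_N=0}\biggl(\int_{DR_g(0,k_1,\dots,k_N)}\psi_1^m\,\wt c_{g,N+1}(e_\alpha\otimes e_{\alpha_1}\otimes\dots\otimes e_{\alpha_N})\biggr):\wh V^{\alpha_1}_{k_1}\cdots\wh V^{\alpha_N}_{k_N}:\,,
\ee
where $DR_g$ is the double ramification (DR) cycle and the colons move all derivatives to the right. The operators
\[
H_{\alpha,m}=u^{m+2}K_{\alpha,m}
\]
are the \emph{quantum DR Hamiltonians} of Buryak and Rossi~\cite{BR}, written in the rescaled variables of Ruzza and Yang~\cite{RY}. The Planck constant is $\hbar=u^2$, the dispersion parameter is given by $\epsilon^2=-\sigma u$, and the Fourier modes are $U_k=uV_k$. By~\cite{BR} these operators commute. They act on each $\Lambda_n\otimes\Bbbk$, where $\Bbbk=\C[[u,\sigma,V_0]]$. We denote by $\m$ the maximal ideal of $\Bbbk$, and by $\wh\otimes$ the $\m$-adically completed tensor product.

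The \emph{spectral problem} asks for the joint spectrum of the $H_{\alpha,m}$. For a partition $\lambda$ let
\be\label{flambda}
f_\lambda(s)=\sum_{i\ge1}e^{s(\lambda_i-i+\frac12)}=\frac1{2\sinh(s/2)}+2\sinh(s/2)\sum_{(i,j)\in\lambda}e^{s(j-i)}=\sum_{k\ge0}Q_k(\lambda)s^{k-1},
\ee
so that $Q_0=1$ and $Q_1=0$. The trivial CohFT gives the quantum KdV hierarchy. In that case Dubrovin~\cite{D} proved that, at $\sigma=V_0=0$, the Schur polynomial $s_\lambda(T)$ is an eigenvector of $K_m$ with eigenvalue $Q_{m+2}(\lambda)$. Ruzza and Yang~\cite{RY} showed that these eigenvectors deform, for every CohFT of rank one. Van Ittersum and Ruzza~\cite{vIR1,vIR2} proved the quasimodularity of the traces, and computed the KdV eigenvalues to first order in $\sigma$. A limit of another rank one hierarchy is described conjecturally in~\cite{BH}. We know of no formula in the literature for the spectrum of the operators~\eqref{K} in higher rank.

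Our first theorem gives such a formula whenever $c$ is semisimple. Let $\pi_1,\dots,\pi_l$ be the primitive idempotents of $V$, and choose $\theta_j$ with $\eta(\pi_j,\pi_j)=\theta_j^{-2}$. By Teleman's theorem~\cite{T}, $c=R.c^{\sf top}$, where $c^{\sf top}$ is the degree zero part of $c$ and $R(z)=1+R_1z+\cdots$ satisfies $R(z)R^*(-z)=1$. We use the conventions of~\cite{PPZ} for Givental's action, so legs carry $R^{-1}(\psi)$. By Mumford's formula, $\wt c=\wt R.c^{\sf top}$ with
\[
\wt R(z)=R(uz)\exp\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}(\sigma z)^{2k-1}.
\]
For $\varphi\in\C[\zeta]\wh\otimes\m$ and $f\in\C((s))$ put
\be\label{Tphi}
\T_\varphi f=\sum_{k\ge0}\frac{s^k}{k!}\varphi(\pa_s)^kf\ \in\ \C((s))\wh\otimes\Bbbk .
\ee
Thus $\T_\varphi$ moves exponents: $\T_\varphi e^{s\zeta}=e^{s(\zeta+\varphi(\zeta))}$.

\begin{shaded}
\begin{theorem}\label{thm1}
Let $c$ be semisimple. Then $\Lambda_n\otimes\Bbbk$ has a basis of common eigenvectors of the $K_{\alpha,m}$, labelled by the $l$-tuples of partitions $\bl=(\lambda^1,\dots,\lambda^l)$ of total weight $|\bl|=n$. The joint spectrum is simple. The eigenvalues $F_{\alpha,m}(\bl)$ are given by
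\be\label{main1}
\frac{\1}{s}+V_0+\sum_{m\ge0}F_{\alpha,m}(\bl)\,e^\alpha s^{m+1}=\wt R(-1/s)\sum_{j=1}^l\T_{\varphi_j}\bigl(\theta_jf_{\lambda^j}(\theta_js)\bigr)\,\pi_j ,
\ee
where $\varphi_1,\dots,\varphi_l\in\C[\zeta]\wh\otimes\m$ are the unique elements for which the right-hand side is $\1/s+V_0+O(s)$.
\end{theorem}
\end{shaded}

The theorem covers the quantum extended Toda hierarchy, the hierarchies of all projective spaces, and those of the $r$-spin classes shifted to a semisimple point. It produces the eigenvalues as power series. Our second theorem sums these series for the projective plane.

Let $c$ be the Gromov--Witten theory of $\PP^2$ with Novikov variable $1$, and let $\sigma=V_0=0$. Denote by $\sH$ the hyperplane class, and by $E_{\alpha,m}(\bl)=u^{m+2}F_{\alpha,m}(\bl)$ the eigenvalues of $H_{\alpha,m}$. Put
\[
h=\i u,\qquad q=e^h,\qquad \kappa=q^{1/2}-q^{-1/2}.
\]
Over an algebraic closure of $\C((u))$, consider the multiplicative Calogero--Moser space (cf.~\cite{Obl})
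\[
\mathcal C_n(q)=\bigl\{(X,Y)\in GL_n\times GL_n:\ \operatorname{rank}(q-XYX^{-1}Y^{-1})=1\bigr\}/GL_n ,
\]
and the function
\[
\W(X,Y)=\tr\bigl(X+Y+X^{-1}Y^{-1}\bigr)
\]
on it. Write $q-XYX^{-1}Y^{-1}=vw$, with a column $v$ and a row $w$. We shall see that $(X,Y)$ is a critical point of $\W$ if and only if there is a matrix $B$, necessarily unique, such that
\be\label{crit}
[B,X]=Y^{-1}-XY,\qquad [B,Y]=YX-X^{-1},\qquad Bv=0,\qquad wB=0 .
\ee

To extract eigenvalues from a solution of~\eqref{crit}, let $A=\C[x^{\pm1},y^{\pm1}][[h]]$ be the quantum torus, with product
$x^ay^b\star x^{a'}y^{b'}=q^{(ab'-a'b)/2}x^{a+a'}y^{b+b'}$. Let $W=x+y+x^{-1}y^{-1}$. Define a $2n\times2n$ matrix $\mathbb L$ over $A$, and a series $\Phi$, by
\be\label{LL}
\mathbb L=W+\kappa\begin{pmatrix}(Y-B)^\top&x+y^{-1}(Y^{-1})^\top\\-y-x^{-1}(X^{-1})^\top&-(X+B)^\top\end{pmatrix},
\ee
\be\label{Phi}
e^{tW}\Phi=\tr e_\star^{t\mathbb L}+\bigl(1-2\tr e^{-t\kappa B}\bigr)e_\star^{tW}.
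\ee
The exponential and the product on the left of~\eqref{Phi} are the commutative ones. Finally, let
$[\,\cdot\,]\colon\C[x^{\pm1},y^{\pm1},t^{\pm1}]\to V[t^{\pm1}]$
be the $\C[t^{\pm1}]$-linear map which sends $1,x,xy$ to $\1,\sH,\sH^2$ and vanishes on the images of $x\pa_x+tx\,\pa_xW$ and $y\pa_y+ty\,\pa_yW$ (Lemma~\ref{lem:osc}). We apply it to $\Phi$ coefficientwise in $h$.

\begin{shaded}
\begin{theorem}\label{thm2}
For every $n\ge1$, the function $\W$ has exactly $\dim\Lambda_n$ critical points on $\mathcal C_n(q)$. They are nondegenerate and are represented by matrices over $\C[[u]]$. They can be labelled by the triples of partitions $\bl$ of weight $n$ in such a way that
\be\label{main2}
\1+\sum_{m\ge0}E_{\alpha,m}(\bl)\,e^\alpha t^{m+2}=[\Phi].
\ee
In particular, the Hamiltonian $H_{\sH,0}$ has the eigenvalues $\frac23u\sin(u/2)\,\W(X,Y)$.
\end{theorem}
\end{shaded}

The space $\Lambda_n$ is also the cohomology of the Hilbert scheme $\Hilb^n(\PP^2)$. For $n\ge2$, let $\beta_0$ be the class of a general positive-dimensional fibre of the Hilbert--Chow morphism. Let $\beta_1$ be the class of the curve obtained by moving one point along a line while the others stay fixed off the line. In the small quantum product we give $d\beta_1+k\beta_0$ the weight $\mathsf Q^d(-q)^k$. The structure constants are then polynomial in $\mathsf Q$ and rational in $q$~\cite{N1,N2,PP}.

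\begin{shaded}
\begin{corollary}\label{cor}
Let $n\ge2$. For all $\mathsf Q\in\C^*$ and all but finitely many $q\in\C^*$, the small quantum cohomology of $\Hilb^n(\PP^2)$ is semisimple. The eigenvalues of quantum multiplication by the first Chern class are, with multiplicities, the critical values of
\[
\tr\bigl(X+Y+\mathsf Q\,X^{-1}Y^{-1}\bigr)\quad\text{on }\mathcal C_n(q).
\]
\end{corollary}
\end{shaded}

For example, for $n=2$ Fricke's trace identity gives the nine critical values $3a\,\mathsf Q^{1/3}$, where $a^3-3a^2+q+2+q^{-1}=0$. The quantum cohomology of $\Hilb^2(\PP^2)$ was computed by Graber~\cite{Gr}. For arbitrary $n$, the known computations concern $\C^2$~\cite{OP2}, the $A_k$ resolutions~\cite{MO}, and fibre classes of elliptic surfaces; see~\cite{ObP2} for the last case and for a survey. For $\C^2$ the spectrum is described by Bethe equations (see~\cite{Lit,Sch}), and~\eqref{crit} plays the same role for $\PP^2$.

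Several ideas in the proofs come from elsewhere. Theorem~\ref{thm1} rests on the solution by Okounkov and Pandharipande of the Gromov--Witten theory of an elliptic curve~\cite{OP1} (see also~\cite{Bur}), and on Givental's formalism~\cite{Giv}. The element $W\in A$ is the quantized mirror curve of local $\PP^2$~\cite{ACDKV}. The complex of Section~\ref{sec:complex} is modelled on the correspondence between Calogero--Moser matrices and ideals of the Weyl algebra~\cite{BW,KKO}. Describing excited states by modifications of a ground state operator is an idea of Bazhanov, Lukyanov and Zamolodchikov~\cite{BLZ}. Corollary~\ref{cor} uses the comparison theorems of Nesterov~\cite{N1,N2} and Pandharipande--Pixton~\cite{PP}.

\paragraph*{Organization of the paper.}
Theorem~\ref{thm1} is proved in Section~\ref{sec2}. Section~\ref{sec3} treats the projective plane and contains the proofs of Theorem~\ref{thm2} and Corollary~\ref{cor}. Section~\ref{sec4} collects checks and open questions.

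\section{The spectral problem for a semisimple CohFT}\label{sec2}

In this section $z=1/s$. For a fixed $\bl$ we abbreviate $f_j(s)=\theta_jf_{\lambda^j}(\theta_js)=1/s+O(s)$.

\subsection{Common eigenvectors and a family of Lagrangians}

\begin{lemma}\label{lem:eigen}
The module $\Lambda_n\otimes\Bbbk$ has a basis of common eigenvectors, labelled by the $\bl$ of weight $n$, such that
\[
\1/s+\sum_mF_{\alpha,m}(\bl)e^\alpha s^{m+1}\equiv\sum_jf_j\pi_j\pmod\m .
\]
The joint spectrum is simple modulo $\m$.
\end{lemma}

\begin{proof}
The argument is that of~\cite{RY}. Take $e_j=\pi_j$. Modulo $\m$ we have $\wt c=c^{\sf top}$. This equals $\theta_j^{2g-2}$ on $\pi_j\otimes\dots\otimes\pi_j$ and vanishes on mixed tensors. Hence $K_{j,m}$ reduces to $\theta_j^m$ times Dubrovin's operator in the variables $T^{j,k}/\theta_j$. It has the eigenvalue $\theta_j^mQ_{m+2}(\lambda^j)$ on $\prod_is_{\lambda^i}(T^i/\theta_i)$.

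Since $f_\lambda$ determines $\lambda$, some finite linear combination of the $K_{j,m}$ has simple spectrum on $\Lambda_n$ modulo $\m$. By Hensel's lemma it is diagonalizable over $\Bbbk$. All the $K_{j,m}$ preserve its eigenlines.
\end{proof}

We write elements of $V((s))$ as
\be\label{darboux}
J=\sum_{k\ge0}\wt a_k(-z)^k+\sum_{k\ge0}p_kz^{-k-1},\qquad \wt a_k=a_k-\delta_{k,1}\1 .
\ee
The vectors $a_k,p_k\in V$ are Darboux coordinates for the symplectic form $\Res_{s=0}\eta(J_1(-s),J_2(s))\,\d s/s^2$.

\begin{lemma}\label{lem:fact}
Let $\Bbbk'$ be any ring of formal power series in finitely many variables, with maximal ideal $\m'$. Let $G\in\operatorname{End}V[z]\wh\otimes\Bbbk'$ satisfy $G\equiv1$ modulo $\m'$, and let $\sum a_kz^k\in V[z]\wh\otimes\m'$. Then there are unique $\varphi_j\in\C[\zeta]\wh\otimes\m'$ such that
\be\label{orbit}
J=G(-z)\sum_j(\T_{\varphi_j}f_j)\,\pi_j
\ee
has the given coordinates $a_k$. If moreover $G(z)G^*(-z)=1$, then the remaining coordinates are $p_k=e^\alpha\,\pa\F^G_\bl/\pa a_k^\alpha$ for some formal power series $\F^G_\bl(a)$.
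\end{lemma}

\begin{proof}
The term of $\T_\varphi f_j$ linear in $\varphi$ is $s\varphi(\pa_s)f_j$. For $\varphi=\zeta^k$ it equals $k!(-z)^k+O(s)$. So the linearized problem is uniquely solvable, and the first claim follows by induction on the $\m'$-adic order.

For the second claim we must show that the graph~\eqref{orbit} is isotropic. As $G(-z)$ is symplectic, it is enough to treat $G=1$ and a single $j$. From~\eqref{Tphi},
\[
\pa_s\T_\varphi=\T_\varphi\circ(\pa_s+\varphi(\pa_s)),\qquad \frac{\d}{\d\tau}\Big|_{\tau=0}\T_{\varphi+\tau\chi}=s\,\T_\varphi\circ\chi(\pa_s).
\]
The substitution $\zeta\mapsto\zeta+\varphi(\zeta)$ is invertible. Hence the tangent space at $g=\T_\varphi f_j$ is topologically spanned by the vectors $s\,\pa_s^kg$, $k\ge0$. Up to sign, the symplectic form on two of them is $\Res g^{(k)}(-s)g^{(k')}(s)\,\d s$. Integration by parts shows that this depends only on $k+k'$. It is also antisymmetric in $k,k'$, so it vanishes.
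\end{proof}

\subsection{The product with an elliptic curve}

Let $\Sigma$ be an elliptic curve with point class $\pt$. Let $\Omega_{g,N}$ be its Gromov--Witten classes, with degree $n$ weighted by $\mathsf q^n$. Let $\bt_k$, $k\ge0$, be general even elements of $V\otimes H^*(\Sigma)$; the coefficients of odd classes are Grassmann variables. Write $\bt(\psi)=\sum\bt_k\psi^k$. For a CohFT $c'$ on $V$ put
\be\label{Z}
Z_{c'}(\bt)=\prod_{k\ge1}(1-\mathsf q^k)^{-l}\,\exp\sum_{g\ge0,\,N\ge1}\frac1{N!}\int_{\overline{\mathcal M}_{g,N}}(c'_{g,N}\otimes\Omega_{g,N})\bigl(\bt(\psi_1),\dots,\bt(\psi_N)\bigr).
\ee
A power series $\F(a)$ can be evaluated at $a_k=\bt_k$ using the cup product of $\Sigma$.

\begin{proposition}\label{prop:Z}
We have $\displaystyle Z_{\wt c}(\bt)=\sum_\bl\mathsf q^{|\bl|}\exp\int_\Sigma\F^{\wt R}_\bl(\bt)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the trivial CohFT, with $G=1$.} The curve $\Sigma$ has no rational curves, so ancestors equal descendants and~\eqref{Z} is the disconnected descendant potential $Z$ of $\Sigma$. Write $\bt_k=a_k+\vartheta_k\gamma+\bar\vartheta_k\bar\gamma+b_k\pt$, where $\gamma\in H^{1,0}$ and $\bar\gamma\in H^{0,1}$. Theorems 1 and 2 of~\cite{OP1} say that
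\be\label{OPinit}
Z|_{a=0}=\sum_\lambda\mathsf q^{|\lambda|}\exp\int_\Sigma\Bigl(\sum_iQ_{i+2}(\lambda)\bt_i+\frac12\sum_{i,j}\binom{i+j}{i}Q_{i+j+1}(\lambda)\bt_i\bt_j\Bigr)\Big|_{a=0}.
\ee
Theorem 3 of~\cite{OP1} says that $Z$ is annihilated, for all $k\ge-1$, by
\be\label{Vir}
\sum_{j}\Bigl((j)_{k+1}\bigl(\wt a_j\pa_{a_{j+k}}+\bar\vartheta_j\pa_{\bar\vartheta_{j+k}}\bigr)+(j+1)_{k+1}\bigl(b_j\pa_{b_{j+k}}+\vartheta_j\pa_{\vartheta_{j+k}}\bigr)\Bigr)+\frac{\delta_{k,-1}}2\int_\Sigma\bt_0^2 .
\ee
Here $(j)_{k+1}=j(j+1)\cdots(j+k)$, and terms with a negative index are omitted. These properties determine $Z$, because~\eqref{Vir} removes the variables $a_{k+1}$ one at a time.

Let $p_i(a)=\pa\F^1_\lambda/\pa a_i$ and $p_{-1}=a_0$. By the proof of Lemma~\ref{lem:fact}, the vector field $J\mapsto s\pa_s^{k+1}J$ is tangent to the graph of $p$. In the coordinates~\eqref{darboux} this means
\be\label{tangent}
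\sum_j(j)_{k+1}\wt a_j\frac{\pa p_i}{\pa a_{j+k}}+(i+1)_{k+1}\,p_{i+k}=0 .
\ee
We also have
\[
\int_\Sigma\F^1_\lambda(\bt)=\sum_ib_ip_i+\sum_{i,j}\frac{\pa p_i}{\pa a_j}\int_\Sigma(\vartheta_i\gamma)(\bar\vartheta_j\bar\gamma).
\]
The operator~\eqref{Vir} annihilates the exponential of this expression. Indeed, the coefficient of $b_i$ is~\eqref{tangent}, and the coefficient of $\int_\Sigma(\vartheta_i\gamma)(\bar\vartheta_j\bar\gamma)$ is the derivative of~\eqref{tangent} in $a_j$. At $a=0$ we have $p_i=Q_{i+2}(\lambda)$, and then~\eqref{tangent} gives $\pa p_i/\pa a_j=\binom{i+j}iQ_{i+j+1}(\lambda)$. This matches~\eqref{OPinit}. Hence $Z=\sum_\lambda\mathsf q^{|\lambda|}\exp\int_\Sigma\F^1_\lambda(\bt)$.

\emph{Step 2: the CohFT $c^{\sf top}$.} The series $Z_{c^{\sf top}}$ is a product of $l$ copies of $Z$, with genus $g$ weighted by $\theta_j^{2g-2}$ in the $j$th copy. By the dimension constraint, this weight replaces $\F^1_\lambda(a_k)$ by $\theta_j\F^1_\lambda(\theta_j^{k-1}a_k)$. The vector dual to $\pi_j$ is $\theta_j^2\pi_j$, so a point $g(s)$ of the graph is replaced by $\theta_jg(\theta_js)\pi_j$. Therefore $Z_{c^{\sf top}}=\sum_\bl\mathsf q^{|\bl|}\exp\int_\Sigma\F^1_\bl(\bt)$.

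\emph{Step 3: Givental's action.} Write $\wt R=e^r$ with $r=\sum_{i\ge1}r_iz^i$, and put $G_\tau=e^{\tau r}$. The linear vector field $J\mapsto r(-z)J$ is $\dot a=-\pa_p\mathfrak h$, $\dot p=\pa_a\mathfrak h$, where
\[
\mathfrak h(a,p)=-\sum_{i,k}\eta(r_i\wt a_k,p_{k+i})+\frac12\sum_{k,k'}(-1)^{k'}\eta(p_k,r_{k+k'+1}p_{k'}).
\]
So $\F^\tau=\F_\bl^{G_\tau}$ satisfies the Hamilton--Jacobi equation $\pa_\tau\F^\tau=\mathfrak h(a,\pa_a\F^\tau)$, up to a constant which $\int_\Sigma$ annihilates.

The $\tau$-derivative of the CohFT $G_\tau.c^{\sf top}$ is a sum of three kinds of terms~\cite{Giv,PPZ}. One inserts $-r(\psi)$ at a leg, or $\psi\,r(\psi)\1$ at an additional point which is then forgotten, or $\sum r_{k+k'+1}\psi'^k(-\psi'')^{k'}$ at a node. Multiply by $\Omega$, use its splitting and unit axioms, and integrate. For $Z^\tau=Z_{G_\tau.c^{\sf top}}$ this gives
\be\label{flow}
\pa_\tau Z^\tau=(\wh{\mathfrak h}+\mathrm{const})Z^\tau,\qquad \wh{\mathfrak h}=\int_\Sigma\mathfrak h(\bt,\nabla).
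\ee
Here $\nabla_k$ is the gradient in $\bt_k$ for the pairing $\eta\otimes\int_\Sigma$. The constant is independent of $\bt$, and accounts for the terms with $N=0$.

For any $\F$ we have $\nabla_k\int_\Sigma\F(\bt)=(\pa_{a_k}\F)(\bt)$. Contracting two gradients of $\int_\Sigma\F(\bt)$ inserts into the integral the self-intersection of the diagonal of $\Sigma$, which is zero. Consequently
\[
\wh{\mathfrak h}\,\exp\int_\Sigma\F(\bt)=\Bigl(\int_\Sigma\mathfrak h\bigl(\bt,(\pa_a\F)(\bt)\bigr)\Bigr)\exp\int_\Sigma\F(\bt).
\]
Thus $\sum_\bl\mathsf q^{|\bl|}\exp\int_\Sigma\F^{G_\tau}_\bl(\bt)$ solves~\eqref{flow} with constant zero. It equals $Z^\tau$ at $\tau=0$ by Step 2. Since $r\equiv0$ modulo $(u,\sigma)$, solutions are determined order by order. So the two series differ by a factor independent of $\bt$. Both equal $\prod_k(1-\mathsf q^k)^{-l}$ at $\bt=0$, so the factor is $1$.
\end{proof}

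\subsection{Proof of Theorem~\ref{thm1}}\label{sec:proof1}

Specialize to $\bt_k=\delta_{k,0}V_0\otimes1+b_k\otimes\pt$. We claim that
\be\label{trace}
Z_{\wt c}(\bt)=\sum_n\mathsf q^n\tr_{\Lambda_n}\exp\sum_mb_m^\alpha K_{\alpha,m}.
\ee
We use two standard facts about connected stable maps to $\PP^1$ relative to $0$ and $\infty$; see~\cite[Section 1]{ObP1}, where the same degeneration is used. Retain the relative markings, and assume that the genus and the number of markings are in the stable range. Then the virtual class pushes forward to zero on the moduli space of curves. If one marking is required to map to a given point, it pushes forward to the DR cycle. The only unstable case is the unmarked totally ramified cover of genus zero, which we call a cylinder.

To compute a term of degree $M$ in $b$, degenerate $\Sigma$ to a cycle of rational curves, with the $M$ point conditions on distinct components, and apply the degeneration formula~\cite{Li}. By the two facts, the source over each component consists of cylinders and of the single piece which carries the point condition. This piece contributes a DR cycle, on which the insertions of $V_0$ are markings of weight zero. A cylinder of degree $k$ contributes $1/k$. A node of multiplicity $k$ contributes $k$, and the splitting axiom of $\wt c$ inserts $\eta^{\alpha\beta}$ at each node of the stabilized curve.

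These are Wick's rules for the trace of a product of $M$ operators~\eqref{K}, because $[\wh V^\alpha_{-k},\wh V^\beta_k]=k\eta^{\alpha\beta}$. In the trace, the closed chains of cylinders give the prefactor of~\eqref{Z}. This proves~\eqref{trace}.

Let $P_{\alpha,m}(\bl)$ be the coefficient of $e^\alpha s^{m+1}$ on the right of~\eqref{main1}; it is well defined by Lemma~\ref{lem:fact}. For our $\bt$ we have $\int_\Sigma\F_\bl^{\wt R}(\bt)=\sum b^\alpha_mP_{\alpha,m}(\bl)$. Fix $n$, and keep a large finite number of the variables $b$. By Proposition~\ref{prop:Z} and~\eqref{trace}, the two finite families
\[
\Bigl(\sum b^\alpha_mP_{\alpha,m}(\bl)\Bigr)_{|\bl|=n},\qquad \Bigl(\sum b^\alpha_mF_{\alpha,m}(\bl)\Bigr)_{|\bl|=n}
\]
in the domain $\Bbbk[b]$ have the same power sums. Hence they agree up to a permutation. By Lemma~\ref{lem:eigen} they agree termwise modulo $\m$, where their members are pairwise distinct. So the permutation is the identity. \hfill$\square$

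\section{The spectral problem for the projective plane}\label{sec3}

Put $x_1=x$, $x_2=y$, $x_3=x^{-1}y^{-1}$. The critical points of $W=x_1+x_2+x_3$ are $x=y=\omega$ with $\omega^3=1$, and the critical values are $3\omega$. The idempotents of $V=\C[\sH]/(\sH^3-1)$ are $\pi_\omega=\frac13\sum_{i=0}^2\omega^{-i}\sH^i$. We take
\[
\theta_\omega=\sqrt3\,\omega,\qquad \nu_\omega=-\i\theta_\omega .
\]
Let $\Gamma$ be the group algebra over $\C[[h]]$ of the free group on $\mathsf X,\mathsf Y$. Define a derivation of $\Gamma$ by
\[
\delta\mathsf X=\mathsf Y^{-1}-\mathsf{XY},\qquad \delta\mathsf Y=\mathsf{YX}-\mathsf X^{-1}.
\]
Then $\delta(\mathsf{XY})=\mathsf{XY}(\mathsf X-\mathsf Y)$ and $\delta(\mathsf{YX})=\mathsf{YX}(\mathsf X-\mathsf Y)$. Hence $\delta$ annihilates $\mathsf C=\mathsf{XY}(\mathsf{YX})^{-1}$. On commutative Laurent polynomials $\delta$ induces the Hamiltonian vector field $\bar\delta$ of $W$. Its linearization at $(\omega,\omega)$ has the eigenvalues $\pm\nu_\omega$.

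\subsection{Critical points}

Write $C=XYX^{-1}Y^{-1}$. Let $\mathcal X$ be the scheme over $\C[[h]]$ of quadruples $(X,Y,v,w)$ such that $C+vw=q$ and $v$ is cyclic for $X,Y$, taken modulo $GL_n$. The quotient is Zariski locally trivial: on a chart one declares $n$ given words applied to $v$ to be the standard basis.

Every pair in $\mathcal C_n(q)$ is irreducible. Indeed, given a nonzero proper invariant subspace, the rank one matrix $vw$ vanishes on it or on the quotient. Taking the determinant of $C$ there gives $q^k=1$ for some $k>0$, which is false. So the geometric generic fibre of $\mathcal X$ is $\mathcal C_n(q)$.

\begin{lemma}\label{lem:lagrange}
The scheme $\mathcal X$ is smooth over $\C[[h]]$, and its special fibre is $\Hilb^n((\C^*)^2)$. On each fibre, the critical points of $\W$ are those at which~\eqref{crit} has a solution $B$. This solution is given by $B\gamma v=\delta(\gamma)v$ for $\gamma\in\Gamma$.
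\end{lemma}

\begin{proof}
For $e\in\{0,1\}$ consider the equation $e\,\d\W+\tr\Xi\,\d(C+vw)=0$ for a Lagrange multiplier $\Xi$. The terms in $\d v$ and $\d w$ give $w\Xi=0$ and $\Xi v=0$. Then $B=q\Xi$ equals $C\Xi=\Xi C$, and
\begin{align*}
\tr\Xi\,\d C&=\tr\bigl((B-Y^{-1}BY)\,\d X\,X^{-1}\bigr)+\tr\bigl((X^{-1}BX-B)\,\d Y\,Y^{-1}\bigr),\\
\d\W&=\tr\bigl((X-Y^{-1}X^{-1})\,\d X\,X^{-1}\bigr)+\tr\bigl((Y-X^{-1}Y^{-1})\,\d Y\,Y^{-1}\bigr).
\end{align*}
For $e=0$, the matrix $B$ commutes with $X,Y$ and kills $v$, so $B=0$. This proves smoothness. For $e=1$ we obtain~\eqref{crit}, and hence the formula for $B$. At $q=1$ the cyclicity of $v$ forces $w=0$~\cite[Proposition 2.8]{Nak}. So the special fibre, being reduced, is the Hilbert scheme.
\end{proof}

\begin{proposition}\label{prop:crit}
The critical points of $\W$ on the special fibre are nondegenerate, and are labelled by the triples $\bl=(\lambda^\omega)$ of weight $n$. Each lifts uniquely to a critical point over $\C[[h]]$. There are no other critical points on $\mathcal C_n(q)$.
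\end{proposition}

\begin{proof}
\emph{The special fibre.} By Lemma~\ref{lem:lagrange} a critical ideal is stable under $\bar\delta$. So it is supported at the points $(\omega,\omega)$. Near such a point choose analytic coordinates with $W=3\omega+\zeta_+\zeta_-$, ordered so that $\bar\delta\zeta_\pm=\mp\nu_\omega\zeta_\pm+\cdots$.

In these coordinates the Hilbert scheme is locally a product of Hilbert schemes of $\C^2$. Up to a constant, $\W$ is the sum of the moment maps of the actions $(\zeta_+,\zeta_-)\mapsto(\tau\zeta_+,\tau^{-1}\zeta_-)$. The fixed points of such an action are the monomial ideals, and the tangent weights are plus and minus the hook lengths~\cite[Chapter 5]{Nak}. This proves the first claim, and Hensel's lemma gives the second.

We define the label $\bl$ by requiring that the monomials $\zeta_+^{j-1}\zeta_-^{i-1}$, $(i,j)\in\lambda^\omega$, form a basis of the quotient ring at $(\omega,\omega)$. In this basis, at $h=0$,
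\be\label{triang}
X,\ Y,\ B\ \text{ are triangular, with diagonal entries }\ \omega,\ \ \omega,\ \ -\nu_\omega(j-i).
\ee

\emph{No critical point escapes to infinity.} Take a solution of~\eqref{crit} over a finite extension of $\C((h))$, with valuation ring $\mathcal O$. It suffices to show that it extends to an $\mathcal O$-point of $\mathcal X$. Put $X_1=X$, $X_2=Y$, $X_3=Y^{-1}X^{-1}$, so that $X_1X_2X_3=1$. We have
\be\label{conj}
YX_1Y^{-1}=C^{-1}X_1,\qquad XX_2X^{-1}=CX_2,\qquad YX_3Y^{-1}=X^{-1}X_3X=X_3C ,
\ee
\be\label{Bquad}
[B,X_1]=X_3X_1-X_1X_2,\qquad[B,X_2]=X_2X_1-X_2X_3,\qquad[B,X_3]=X_2X_3-X_1X_3 .
\ee
From $\det C=1$ we get $wv=q-q^{1-n}\in h\mathcal O$.

For a nonempty word $f$ of length $|f|$ in the letters $X_i$, consider the numbers
\be\label{radius}
|\tr f|^{1/|f|},\qquad |wfv/h|^{1/|f|}.
\ee
The ring of traces of generic matrices is generated by finitely many traces of words, and the words span a finitely generated graded module over it~\cite{Pr}. Hence the numbers~\eqref{radius} have a maximum. After a further finite extension it equals $|\rho|$ for a scalar $\rho$. Since $\tr X_1X_2X_3=n$, we have $|\rho|\ge1$.

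Put $Z_i=X_i/\rho$ and $\Pi=\mathcal O\langle Z_1,Z_2,Z_3\rangle v$. For a word $f$ in the $Z_i$, the functional $wf$ maps $\Pi$ into $h\mathcal O$. By irreducibility these functionals span the dual space, and $\Pi$ spans the whole space. So $\Pi$ is a lattice, and $C=q-vw\equiv1$ modulo $h$ on it. By~\eqref{Bquad} and $Bv=0$, the matrix $B/\rho$ preserves $\Pi$. If $|\rho|=1$, then $X^{\pm1}$ and $Y^{\pm1}$ preserve $\Pi$, and we have the required $\mathcal O$-point.

Suppose that $|\rho|>1$. Denote by a bar the reduction modulo the maximal ideal. By~\eqref{conj} the $\bar Z_i$ commute, and $\bar Z_1\bar Z_2\bar Z_3=0$. The equations~\eqref{crit} give
\[
\tr f(Z_1-Z_3)=\tr\frac B\rho\,(YfY^{-1}-f),\qquad \tr f(Z_3C-Z_2)=\tr\frac B\rho\,(XfX^{-1}-f).
\]
By~\eqref{conj}, the first right-hand side reduces to zero for every word $f$ in the $Z_i$. The second does so for every word in $Z_1,Z_2$. Thus each joint eigenvalue $(z_1,z_2,z_3)$ of the $\bar Z_i$ satisfies $z_1=z_3$, and then $z_2=z_3$. As $z_1z_2z_3=0$, the $\bar Z_i$ are nilpotent. So $\tr\bar f=0$ for every nonempty word.

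Let $\bar w$ be the reduction of $w/h$. Then $(C-1)/h$ reduces to $1-\bar v\bar w$. Any nonzero $\bar f$, with $f$ nonempty, is the reduction of one of the words
\[
Z_1^aZ_2^b,\qquad Z_1^aZ_3^b,\qquad Z_2^aZ_3^b,\qquad Z_1^b\qquad(a\ge0,\ b>0).
\]
Conjugate these by $X$, $X^{-1}$, $Y$, $Y$ respectively, using~\eqref{conj}. The trace does not change. Its variation divided by $h$ reduces to $\pm b\tr\bigl((1-\bar v\bar w)\bar f\bigr)$. Hence $\bar w\bar f\bar v=\tr\bar f=0$. All the numbers~\eqref{radius} are therefore smaller than $|\rho|$, which is a contradiction.
\end{proof}

From now on $(X,Y,v,w,B)$ is the critical point over $\C[[h]]$ labelled by $\bl$. Multiplying the first two equations of~\eqref{crit} by $X^{-1}$ and $Y^{-1}$ and taking traces, we find
\be\label{thirds}
\tr X=\tr Y=\tr X^{-1}Y^{-1}=\W/3 .
\ee

\subsection{Oscillatory integrals}

For each $\omega$ choose coordinates $\mathsf x,\mathsf y$, obtained from $\log(x/\omega),\log(y/\omega)$ by a matrix in $SL_2(\C)$, such that $W=3\omega+\nu_\omega\mathsf{xy}+\cdots$. For a Laurent polynomial $g$, define $\langle g\rangle_\omega\in\C[[1/t]]$ by expanding $g\,e^{t(W-3\omega-\nu_\omega\mathsf{xy})}$ in $\mathsf x,\mathsf y$ and applying the rule
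\be\label{wick}
\mathsf x^i\mathsf y^j\longmapsto\delta_{i,j}\,i!\,(-t\nu_\omega)^{-i}.
\ee
This is a constant times the stationary phase expansion of $t\,e^{-3\omega t}\int g\,e^{tW}\frac{\d x\,\d y}{xy}$ at $(\omega,\omega)$. Its leading term is $g(\omega,\omega)$.

Put $\xi_i=tx_i$ and
\[
\mathcal S=\C[\xi_1,\xi_2,\xi_3,t]\subset\C[x^{\pm1},y^{\pm1},t];
\]
the only relation is $\xi_1\xi_2\xi_3=t^3$. For $g\in\mathcal S$ let $g^{(i)}\in\C[\xi_i,t]/(t^2)$ be its class modulo $t^2$ and the $\xi_j$ with $j\ne i$. The first statement of the next lemma is Givental's description of the $R$-matrix of $\PP^2$~\cite{Giv}. We include the proof to fix the conventions.

\begin{lemma}\label{lem:osc}
The map $[\,\cdot\,]$ of the Introduction exists, is unique, and is given by
\be\label{RI}
[g]=R(-1/t)\sum_\omega\langle g\rangle_\omega\,\pi_\omega .
\ee
For $g\in\mathcal S$ we have $[g]=g_0\1+g_1t\sH+g_2t^2\sH^2$ with $g_0,g_1,g_2\in\C[t]$. Modulo $t^2$,
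\be\label{axes}
g_0\equiv g^{(1)}(0),\qquad g_1\equiv\sum_{i=1}^3\int_{-\infty}^0\bigl(g^{(i)}(\xi)-g^{(i)}(0)\bigr)e^\xi\,\frac{\d\xi}\xi .
\ee
\end{lemma}

\begin{proof}
Write $\sim$ for equality modulo the images of $x\pa_x+\xi_1-\xi_3$ and $y\pa_y+\xi_2-\xi_3$. For a monomial $\xi^k=\xi_1^{k_1}\xi_2^{k_2}\xi_3^{k_3}$, the class of $(\xi_i+k_i)\xi^k$ does not depend on $i$. So any two monomials of the same degree are equivalent up to monomials of lower degree. In degree at least $3$ one of them is divisible by $\xi_1\xi_2\xi_3=t^3$. By induction, every monomial is equivalent to a $\C[t^3]$-linear combination of $1,\xi_1,\xi_1\xi_2$. This proves uniqueness and the polynomiality of the $g_i$.

The functionals $\langle\cdot\rangle_\omega$ respect $\sim$. For $g$ independent of $t$ they satisfy $t\pa_t\langle g\rangle_\omega=\langle(1+tW-3\omega t)g\rangle_\omega$. Moreover
\[
tW\sim3tx,\qquad tW\cdot x\sim3txy-x,\qquad tW\cdot xy\sim3t-2xy .
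\]
Let $S(t)=1+O(1/t)$ be the endomorphism of $V$ which sends $\1,\sH,\sH^2$ to $\sum_\omega\langle g\rangle_\omega\pi_\omega$ for $g=1,x,xy$. Let $\mu\,\sH^i=(i-1)\sH^i$, and let $\mathcal U$ be quantum multiplication by $3\sH$. The formulas above say that $t\pa_tS=-S\mu+t[S,\mathcal U]$. Writing $S^{-1}=\sum R'_k(-1/t)^k$, we get $[R'_{k+1},\mathcal U]=(k+\mu)R'_k$. This is the recursion which determines the $R$-matrix of a homogeneous CohFT~\cite{T,PPZ}. So $S^{-1}=R(-1/t)$, which proves existence and~\eqref{RI}.

Finally, consider the assignment $\xi^k\mapsto\prod_i\prod_{j=0}^{k_i-1}(t\sH-j)$, with cup products. It respects the relations used in the first paragraph, kills the multiples of $\xi_1\xi_2\xi_3$, and agrees with $[\,\cdot\,]$ on $1,\xi_1,\xi_1\xi_2$. So it computes $g_0,g_1,g_2$ modulo $t^3$. Modulo $\sH^2$ it kills mixed monomials, and it sends $\xi_i^k$, $k\ge1$, to $(-1)^{k-1}(k-1)!\,t\sH$. This gives~\eqref{axes}.
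\end{proof}

\begin{lemma}\label{lem:Phi}
We have $\Phi\in\mathcal S[[h]]$ and $[\Phi]\in\1+t^2V[t][[h]]$. The coefficient of $t^2\sH$ in $[\Phi]$ is $-h\kappa\W/3$.
\end{lemma}

\begin{proof}
We have $\mathbb L\equiv W$ modulo $h$. So $\Psi=e^{-tW}e_\star^{t\mathbb L}$ solves an equation $\pa_t\Psi=h\mathcal D\Psi$, where $\mathcal D$ is a series in $h$ of differential operators depending polynomially on $t$. The same applies to $e_\star^{tW}$. Hence each coefficient of $\Phi$ in $h$ is a polynomial in $t$.

The $\star$-product of monomials is a multiple of their ordinary product. In $\tr(t\mathbb L)^{\star k}$, a diagonal block contributes one of the monomials $\xi_i,t$. The two off-diagonal blocks occur equally often, and a pair of them contributes one of
\be\label{pairs}
t^2xy=\xi_1\xi_2,\qquad t^2,\qquad t^2x^{-1}y^{-1}=t\xi_3 .
\ee
All these lie in $\mathcal S$. Thus $\Phi\in\mathcal S[[h]]$.

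We now compute the $\Phi^{(i)}$. By~\eqref{thirds}, the terms of~\eqref{Phi} without off-diagonal blocks sum to
\[
e_\star^{tW}\bigl(1+t\kappa\tr(Y-X)+O(t^2)\bigr)=e_\star^{tW}\bigl(1+O(t^2)\bigr).
\]
All monomials~\eqref{pairs} have class zero for $i=1,2$, so $\Phi^{(1)}=\Phi^{(2)}=1$. For $i=3$, only a single pair of the last kind survives. We have
\[
x^{-1}\star\xi_3=q\,\xi_3\star x^{-1},\quad y^{-1}\star\xi_3=q^{-1}\xi_3\star y^{-1},\quad x^{-1}\star y^{-1}=q^{1/2}x_3,\quad y^{-1}\star x^{-1}=q^{-1/2}x_3 .
\]
The second order term of Duhamel's expansion therefore gives
\[
e^\xi\bigl(\Phi^{(3)}(\xi)-1\bigr)=-\kappa^2\,\frac\W3\,t\xi\int_0^1(1-\tau)\Bigl(q^{1/2}e^{(1-\tau+\tau q)\xi}+q^{-1/2}e^{(1-\tau+\tau/q)\xi}\Bigr)\d\tau .
\]
Apply~\eqref{axes}, and replace $\tau$ by $1-\tau$ in the second summand. Modulo $t^2$ we get $\Phi_0\equiv1$ and
\[
\Phi_1\equiv-\kappa^2\,\frac\W3\,t\int_0^1\frac{q^{1/2}\,\d\tau}{1-\tau+\tau q}=-h\kappa\,\frac\W3\,t.\qedhere
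\]
\end{proof}

\subsection{A complex over the quantum torus}\label{sec:complex}

Define a homomorphism $\Gamma\to A$, $\gamma\mapsto\hat\gamma$, by $\hat{\mathsf X}=q^{1/2}x$ and $\hat{\mathsf Y}=q^{-1/2}y$. Then $\hat{\mathsf C}=q$. Checking on the generators, we find $W\star\hat\gamma-\hat\gamma\star W=\kappa\,\wh{\delta\gamma}$.

Let $\mathcal M$ be the space of row vectors of length $n$ over $A$. It is a $\Gamma$-bimodule: $\Gamma$ acts on the left through $\hat\gamma$, and on the right through the matrices $X,Y$. Both actions commute with right $\star$-multiplication by $A$. Consider the complex of free right $A$-modules
\[
\K^0=\mathcal M\ \xrightarrow{\ \d\ }\ \K^1=\operatorname{Der}(\Gamma,\mathcal M)\oplus A\ \xrightarrow{\ \d\ }\ \K^2=\mathcal M,
\]
\[
\d\sr=(D_\sr,\ \sr v),\quad D_\sr(\gamma)=\gamma\sr-\sr\gamma,\qquad\qquad \d(D,a)=D(\mathsf C)-aw .
\]
Its ranks are $n,2n+1,n$, and $\d^2\sr=\sr(q-C-vw)=0$. For an endomorphism of $\K$, written as a triple of matrices, put $\Str=\tr_{\K^1}-\tr_{\K^0}-\tr_{\K^2}$.

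\begin{lemma}\label{lem:complex}
After inverting $h$, the first differential of $\K$ has a left inverse and the second has a right inverse. The complex $\K$ has an endomorphism $L$ with $\Str e_\star^{tL}=e^{tW}\Phi$. Its matrices are $W-\kappa B^\top$ on $\K^0$ and $\K^2$, and $\mathbb L\oplus W$ on $\K^1$.
\end{lemma}

\begin{proof}
We have $\sr\gamma v=\hat\gamma\star(\sr v)-D_\sr(\gamma)v$, and the vectors $\gamma v$ span. This gives a left inverse of the first differential.

A derivation is freely determined by $\sr_1=D(\mathsf X)$ and $\sr_2=D(\mathsf Y)$. Applying $D$ to $\mathsf{XY}=\mathsf{CYX}$ gives
\be\label{image}
\d(D,a)\,YX=(\sr_1Y-q\,\hat{\mathsf Y}\star\sr_1)+(\hat{\mathsf X}\star\sr_2-q\,\sr_2X)-a\,wYX .
\ee
Invert $h$, and consider the rows over $\C((h))$ all of whose multiples by elements of $A$ have the form~\eqref{image}. They form a subspace which contains $wYX\ne0$ and is stable under $X$ and $Y$. By irreducibility it is the whole space. So the second differential is surjective, and it splits because $\K^2$ is free.

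On $\mathcal M$ put $L\sr=W\star\sr-\kappa\,\sr B$. By~\eqref{crit},
\[
L(\gamma\,\sr\,\gamma')=\gamma(L\sr)\gamma'+\kappa\,\delta(\gamma)\,\sr\,\gamma'+\kappa\,\gamma\,\sr\,\delta(\gamma').
\]
Hence $L\circ D-\kappa D\circ\delta$ is a derivation whenever $D$ is, and it equals $D_{L\sr}$ for $D=D_\sr$. On $\K^1$ put $L(D,a)=(L\circ D-\kappa D\circ\delta,\ W\star a)$. Since $Bv=0$, $wB=0$ and $\delta\mathsf C=0$, the map $L$ commutes with $\d$. Finally,
\[
D(\delta\mathsf X)=-\sr_1Y-q^{1/2}(x\star\sr_2+y^{-1}\star\sr_2Y^{-1}),\qquad D(\delta\mathsf Y)=\sr_2X+q^{-1/2}(y\star\sr_1+x^{-1}\star\sr_1X^{-1}).
\]
So the matrix of $L$ in the coordinates $(\sr_1^\top,q^{1/2}\sr_2^\top)$ is~\eqref{LL}, and the formula for $\Str e^{tL}_\star$ is~\eqref{Phi}.
\end{proof}

Thus the cohomology of $\K[h^{-1}]$ is a projective module of rank one. We use this to show that, near each critical point of $W$, the operator $L$ acts on it as a function of a harmonic oscillator.

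\begin{proposition}\label{prop:local}
Put $\ve=h^{1/2}$ and $s=ut$. For each $\omega$ there is $\varphi_\omega\in\ve\,\C[\zeta][[\ve]]$ such that
\[
\langle\Phi\rangle_\omega=s\,\T_{\varphi_\omega}\bigl(\theta_\omega f_{\lambda^\omega}(\theta_\omega s)\bigr).
\]
\end{proposition}

\begin{proof}
Write $\theta,\nu,\lambda$ for $\theta_\omega,\nu_\omega,\lambda^\omega$. Let $\mathcal A=\C[\sa,\sfb]((\ve))$, with the Moyal product normalized by $\sa\star\sfb-\sfb\star\sa=1$. It is a domain. The substitution $\mathsf x=\ve\sa$, $\mathsf y=\ve\sfb$ is a homomorphism $A\to\mathcal A$, and we extend the scalars of $\K$ to $\mathcal A$. The element $\sI=\sa\sfb$ satisfies $[\sI,\sfb]=\sfb$ and $[\sI,\sa]=-\sa$. In this proof, products of matrices and polynomials in $\sI$ are formed with~$\star$.

\emph{Step 1: the leading term.} Put $\wt L=(L-3\omega)/u$. It has no negative powers of $\ve$, and
\[
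\wt L=\theta(\sI+\mathsf M)+O(\ve).
\]
Here $\mathsf M$ is the constant matrix $\nu^{-1}(L-W)/\kappa$, evaluated at $h=0$ and $x=y=\omega$.

By~\eqref{triang}, a box $(i,j)\in\lambda^{\omega'}$ gives the eigenvalue $\nu_{\omega'}(j-i)$ of $\nu\mathsf M$ on $\K^0$ and on $\K^2$. On $\K^1$ it gives the same number shifted by the two eigenvalues of
\[
\begin{pmatrix}\omega'&\omega+(\omega\omega')^{-1}\\-\omega-(\omega\omega')^{-1}&-\omega'\end{pmatrix}.
\]
For $\omega'\ne\omega$ this matrix is nilpotent, because $\omega+(\omega\omega')^{-1}=-\omega'$. For $\omega'=\omega$ its eigenvalues are $\pm\nu$. The summand $A$ of $\K^1$ gives the eigenvalue $0$. By~\eqref{flambda},
\be\label{char}
\Str e^{s\mathsf M}=1+(e^s-2+e^{-s})\sum_{(i,j)\in\lambda}e^{s(j-i)}=2\sinh(s/2)\,f_\lambda(s).
\ee

\emph{Step 2: Birkhoff normal form.} Let $\mathsf M_{\sf ss}$ be the semisimple part of $\mathsf M$, and put $N=\theta(\sI+\mathsf M_{\sf ss})$. The commutator with $N$ is diagonalizable on matrices over $\C[\sa,\sfb]$. The commutator with $\wt L|_{\ve=0}$ differs from it by a commuting nilpotent operator, so it is invertible on every eigenspace with nonzero eigenvalue. We can therefore change the basis of each $\K^i$ by a matrix $1+O(\ve)$, order by order, so that $\wt L$ commutes with $N$.

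Now decompose $\d$ into eigencomponents for the commutator with $N$. Each component commutes with $\wt L$. If its eigenvalue is nonzero, its lowest term in $\ve$ must vanish, so the component is zero. Hence $N$ commutes with $\d$. Replacing the one-sided inverses of Lemma~\ref{lem:complex} by their components of eigenvalue zero, we obtain a splitting
\be\label{split}
1=P+\d\,\chi+\chi\,\d
\ee
which commutes with $N$. Here $P$ is a projector onto a direct summand $M\subset\K^1$ representing the cohomology.

\emph{Step 3: on $M$, the operator $\wt L$ is a function of $N$.} For $k\in\C$ let
\[
\K_k=\{e\in\K:\ Ne=\theta\,e\star(\sI+k)\}.
\]
This is a complex of free modules over the commutative domain $\C[\sI]((\ve))$. An eigenvector $e$ of $\mathsf M_{\sf ss}$ with eigenvalue $k'$ contributes one basis element if $k-k'\in\Z$, namely $e\,\sfb^{k-k'}$ or $e\,\sa^{k'-k}$. Otherwise it contributes none.

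The splitting~\eqref{split} restricts to $\K_k$. So the cohomology $M_k=M\cap\K_k$ is projective. By~\eqref{char} its rank is $1$ if $k\in\Z$, and $0$ otherwise. For $k\in\Z$, the map induced by $\wt L$ on $M_k$ is therefore right multiplication by a scalar $y_k(\sI)$, equal to the supertrace of $\wt L$ on $\K_k$. In particular $y_k\in\C[\sI][[\ve]]$ and $y_k(\sI)\equiv\theta(\sI+k)$ modulo $\ve$.

Right multiplication by $\sfb$ maps $M_k$ to $M_{k+1}$ and commutes with $\wt L$. We have $\sI\star\sfb=\sfb\star(\sI+1)$, and $M$ is torsion free. Hence $y_{k+1}(\sI)=y_k(\sI+1)$. Write $y_0(\sI)=\theta\sI+\varphi(\theta\sI)$, with $\varphi\in\ve\,\C[\zeta][[\ve]]$. Then $\wt L$ and $N+\varphi(N)$ induce the same map on every $M_k$. The $M_k$ generate $M$, so they induce the same map on $M$.

\emph{Step 4: traces.} Give $\sa^i\sfb^js^m$ the weight $2m-i-j$. Let $\mathcal G\subset\C[\sa,\sfb][[s]]((\ve))$ consist of the series $g\,e^{s\theta\sa\sfb}$ such that each coefficient of $g$ in $\ve$ has only finitely many monomials of weight below any given bound. The space $\mathcal G$ is stable under $\pa_\sa,\pa_\sfb,\pa_s$ and under multiplication by $\sa$, $\sfb$ and $\C[[s]]$. So it is an $\mathcal A$-bimodule. Define $\int\colon\mathcal G\to\C((s))((\ve))$ termwise by
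\be\label{gauss}
\int\sa^i\sfb^je^{s\theta\sa\sfb}=\delta_{i,j}\,i!\,(-s\theta)^{-i}s^{-1}.
\ee
This functional commutes with $\pa_s$ and kills the images of $\pa_\sa$ and $\pa_\sfb$. These images are the commutators with $\sfb$ and $\sa$. Hence $\int$ kills all commutators with elements of $\mathcal A$.

Mehler's formula
\[
e_\star^{s\theta\sI}=\frac{\exp\bigl(2\tanh(s\theta/2)\,\sa\sfb\bigr)}{\cosh(s\theta/2)}
\]
shows that $e_\star^{s\theta\sI}\in\mathcal G$ and $\int e_\star^{s\theta\sI}=\theta/(2\sinh(s\theta/2))$. Let $L'$ be any matrix of the form $\theta\sI+\mathrm{const}+O(\ve)$. The commutator with $\sI$ preserves the degree in $\sa,\sfb$. So, by Duhamel's expansion, each coefficient in $\ve$ of $e_\star^{sL'}\star e_\star^{-s\theta\sI}$ has bounded degree in $\sa,\sfb$. Hence $e_\star^{sL'}$ has entries in $\mathcal G$, and $\int\tr e_\star^{sL'}$ is unchanged by the change of basis in Step 2.

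If $L'$ is an endomorphism of the complex $\K$, then~\eqref{split} and the cyclicity of $\int\tr$ give
\[
\int\Str e_\star^{sL'}=\int\tr\bigl(P\,e_\star^{sL'}P\bigr).
\]
The right-hand side depends only on the map which $L'$ induces on $M$. By Step 3 and~\eqref{char},
\[
\int\Str e_\star^{s\wt L}=\int\Str e_\star^{s(N+\varphi(N))}=\sum_{k\ge0}\frac{s^k}{k!}\varphi(\pa_s)^k\int\Str e_\star^{sN}=\T_\varphi\bigl(\theta f_\lambda(\theta s)\bigr).
\]
In the original basis, $\Str e_\star^{s\wt L}=\Phi\,e^{t(W-3\omega)}$ by Lemma~\ref{lem:complex}. The change of variables from $(\mathsf x,\mathsf y,t,h)$ to $(\sa,\sfb,s,\ve)$ is injective on monomials. It turns $t\nu\mathsf{xy}$ into $s\theta\sa\sfb$, and the rule~\eqref{wick} into $s$ times the rule~\eqref{gauss}. So the left-hand side is $s^{-1}\langle\Phi\rangle_\omega$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

The statements on the critical points are contained in Proposition~\ref{prop:crit}.

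By Lemma~\ref{lem:Phi} and Proposition~\ref{prop:local}, the series $\langle\Phi\rangle_\omega$ contains only monomials $t^mu^k$ with $k\ge0$ and $k\ge m$. It is thus a power series in $s$ and $1/t=u/s$. Its product with $R(-1/t)$ is therefore the same in the variables $(t,h)$ as in the variables $(s,\ve)$. By~\eqref{RI} and Proposition~\ref{prop:local},
\[
s^{-1}[\Phi]=R(-u/s)\sum_\omega\T_{\varphi_\omega}\bigl(\theta_\omega f_{\lambda^\omega}(\theta_\omega s)\bigr)\pi_\omega .
\]
By Lemma~\ref{lem:Phi} the left-hand side is $\1/s+O(s)$. The uniqueness in Lemma~\ref{lem:fact}, over $\Bbbk'=\C[[\ve]]$, shows that the $\varphi_\omega$ are those of Theorem~\ref{thm1}. Multiplying~\eqref{main1} by $s=ut$ now gives~\eqref{main2}.

The vector dual to $\sH$ is $\sH$. So the last assertion follows from Lemma~\ref{lem:Phi} and $-h\kappa=2u\sin(u/2)$. \hfill$\square$

\subsection{Proof of Corollary~\ref{cor}}

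Consider the Gromov--Witten theory of $\PP^2\times\PP^1$ in the classes $(d,n)$, relative to fibres of the projection to $\PP^1$. Sources may be disconnected, but have no unmarked contracted connected components. We sum over $d$, and over the genus with weight $u^{2g-2}$. Relative conditions are partitions of $n$ weighted by $H^*(\PP^2)$. They span $\Lambda_n$, which Nakajima's basis identifies with $H^*(\Hilb^n(\PP^2))$.

By the degeneration formula, the invariants relative to three fibres define a commutative algebra $\mathcal Q_n$ on $\Lambda_n\otimes\C((u))$. The theory relative to two fibres (the tube) is the identity operator, and the theory relative to one fibre (the cap) is the unit.

We use two comparison results; see~\cite{N2} for their combination.
\begin{itemize}
\item By Nesterov's wall-crossing for del Pezzo surfaces~\cite{N1}, the coefficient of $\mathsf Q^d$ in a genus zero three-point function of $\Hilb^n(\PP^2)$, multiplied by $(-q)^n(1-q)^{3d}$, is the corresponding series of relative stable pair invariants in the variable $-q$.
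\item By Pandharipande and Pixton~\cite{PP}, the latter series is rational. At $q=e^{\i u}$, and after multiplication by $q^{-(3d+2n)/2}$, it equals $(-\i u)^{3d-n+\ell_1+\ell_2+\ell_3}$ times the relative Gromov--Witten series. Here $\ell_1,\ell_2,\ell_3$ are the lengths of the three partitions.
\end{itemize}
Together they say that rescaling the basis vectors of length $\ell$ by $(-\i u)^{\ell-n}$ identifies the small quantum cohomology at
\be\label{Qvalue}
q=e^{\i u},\qquad \mathsf Q^{1/3}=\frac{\sin(u/2)}{u/2}
\ee
with $\mathcal Q_n$. Let $D$ be the class of the divisor of subschemes meeting a line. It has length $n$, so the identification preserves it. The first Chern class of the Hilbert scheme is $3D$.

Insert one descendant $\tau_m(e_\alpha\times\pt)$ into the tube. Degenerating the tube so that the insertion lies on a cap, we see that the resulting operator is multiplication by an element of $\mathcal Q_n$. We can also compute this operator from the product formula~\cite{LQ}, the two facts recalled in Section~\ref{sec:proof1}, and the relation between descendants and ancestors of $\PP^2$~\cite{KM}. It equals $u^{-2}H_{\alpha,m}$, plus a linear combination of the $H_{\beta,m'}$ with $m'<m$, plus a scalar coming from the one-point genus zero invariants of $\PP^2$.

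By induction on $m$, every $H_{\alpha,m}$ is multiplication by an element of $\mathcal Q_n$. By Theorem~\ref{thm1} these operators generate a diagonal algebra of dimension $\dim\Lambda_n$. Hence $\mathcal Q_n$ is a product of copies of $\C((u))$.

For the insertion $\tau_0(\sH\times\pt)$ the scalar vanishes for dimension reasons, so the operator is $u^{-2}H_{\sH,0}$. The cap with this insertion contributes, in the class $(d,n)$, a cohomology class of complex degree $1-3d$ on the Hilbert scheme. So only $d=0$ contributes. Then each connected component of the source maps to a point of $\PP^2$, and contracted marked components contribute zero for dimension reasons. We may therefore move $\sH$ to a relative marking and remove $\pt$ by the divisor equation. The cap without insertions is the unit, that is, the partition $(1^n)$ with trivial weights. So the cap with the insertion is $D$, and $u^{-2}H_{\sH,0}$ is multiplication by $D$.

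By Theorem~\ref{thm2}, the eigenvalues of $3D$ at the point~\eqref{Qvalue} are $\mathsf Q^{1/3}\W(X,Y)$, where $(X,Y)$ runs over the critical points. Rescaling $X$ and $Y$ by $\mathsf Q^{1/3}$ shows that these are the critical values of $\tr(X+Y+\mathsf QX^{-1}Y^{-1})$. The quantum product is homogeneous, with $\deg\mathsf Q=3$ and $\deg q=0$. So this statement and semisimplicity hold for every $\mathsf Q\ne0$.

Finally, the quantum cohomology and the critical scheme are both defined over the subfield $\C(q)$ of $\C((u))$. Semisimplicity, the reducedness of the critical scheme and the equality of the characteristic polynomials descend to $\C(q)$. They therefore hold for all but finitely many complex values of $q$. \hfill$\square$

\section{Further remarks}\label{sec4}

Equation~\eqref{main1} is easy to solve order by order. For the trivial CohFT at $V_0=0$ one finds $\varphi=\frac\sigma{24}(\zeta^2+2Q_2)+O(\sigma^2)$, and
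\[
F_m=Q_{m+2}+\frac\sigma{24}\bigl(2Q_2Q_{m+1}+m(m+3)Q_{m+3}\bigr)+O(\sigma^2).
\]
This is the first order formula of van Ittersum and Ruzza~\cite{vIR2}. For $m=1$ and the empty partition it gives $\sigma/2880$, the constant term of the Hamiltonian $K_1$ in~\cite{RY}.

At a semisimple point of small quantum cohomology, the eigenvalues of the first Chern class are canonical coordinates. The eigenvalues of any other divisor are their derivatives along that divisor. So Corollary~\ref{cor} determines the joint spectrum of all divisor classes on $\Hilb^n(\PP^2)$.

Let us also say what is not proved here. The proof of Corollary~\ref{cor} identifies the quantum cohomology with the Jacobian ring of $\W$ over $\C((u))$; we have not shown that this identification is defined over $\C(q)$. We expect an analogue of Theorem~\ref{thm2} for the other toric surfaces, with the trace of their mirror potentials in place of $\W$. The conjecture of Ruzza and Yang~\cite{RY} on the irreducibility and the genus of the spectral curves of the quantum KdV hierarchy is not settled by our results.

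\end{document}
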